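\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\new\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\QS}{\mathcal{QS}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\hh}{\mathrm h}
\newcommand{\hmu}{\hat\mu}
\newcommand{\bx}{\bar x}
\newcommand{\hC}{\widehat C}

\begin{document}

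\title[From few periodic orbits to holomorphic curves]
{From few periodic orbits to holomorphic curves: a sharp inequality via
quantum Steenrod powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D40, 53D45, 37J12}

\begin{abstract}
To a non-degenerate Hamiltonian diffeomorphism $\varphi$ of a closed
symplectic manifold and a prime $p$ we attach an integer, the $p$-twist,
computed from the fixed points and the Floer complex of $\varphi$ alone. We
show that if $\varphi$ has fewer simple $p$-periodic orbits than its
$p$-twist, then the quantum Steenrod $p$-th power of the top degree class is
deformed, by spheres of area at most $p$ times the Hofer norm of $\varphi$.
Both bounds are sharp for every $p$. This extends to arbitrary non-degenerate
maps a criterion known for pseudo-rotations. In particular, on a manifold
which is not uniruled, a strongly non-degenerate map with the minimal number
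of fixed points has at least $\rho p-2n$ simple orbits of every large prime
period $p$, with an explicit $\rho>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, $\varpi$ the
generator of its top degree cohomology, and $\QS_p$ the quantum Steenrod
$p$-th power. \c Cineli, Ginzburg and G\"urel proved in \cite{CGG} that if $M$
is monotone and carries a pseudo-rotation, then $\QS_2(\varpi)$ is
\emph{deformed}, i.e., differs from the classical Steenrod square. Here a
pseudo-rotation is a Hamiltonian diffeomorphism all of whose iterates are
non-degenerate and have zero Floer differential. When $\QS_p(\varpi)$ is
deformed for some $p$, the manifold is \emph{uniruled}: for each compatible
$J$, every point lies on a non-constant $J$-holomorphic sphere.

Shelukhin obtained the first result of this kind, \cite{Sh1}, and then allowed
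degenerate pseudo-rotations, \cite{Sh2}. Rezchikov related the deformation of
$\QS_p(\varpi)$ to rational Gromov--Witten invariants, \cite{Re}. The closest
work to ours is the recent paper \cite{BSWX} by Bai, Shelukhin, Wilkins and
Xu, which extends the theorem to all primes and all closed manifolds. They
also prove that if $\QS_p(\varpi)$ is undeformed for infinitely many $p$, then
a map with the homologically minimal number of fixed points has infinitely
many periodic points; for non-degenerate maps they find a simple $p$-periodic
orbit for infinitely many primes $p$. See \cite[Sect.\ 1.2]{BSWX}.

These arguments require the Floer differential to vanish both for the map and
for its iterates, and so a single new periodic orbit stops them. In this paper
we assume neither. We find how many $p$-periodic orbits a map may have while
still forcing $\QS_p(\varpi)$ to be deformed. The threshold is an explicit
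combination of Conley--Zehnder indices of iterated fixed points. For a map with
the minimal number of fixed points it grows linearly with $p$. Read backwards,
the result is a Poincar\'e--Birkhoff theorem for manifolds which are not
uniruled, and on the two-torus it reproduces the classical count exactly. We
also bound the area and the Chern number of the spheres detected.

As in \cite{CGG}, the proof compares the action filtration with divisibility
by the equivariant parameter $\hh$, using the leading term of the equivariant
pair-of-pants product found in \cite{Se,ShZ}. From \cite{Sh3} we borrow the
description of the Tate complex of $\varphi^p$ in terms of the barcode of
$\varphi$. The new point is to apply this comparison to a determinant. We
border the matrix of the equivariant differential by a cocycle and compute the
leading coefficient of one of its maximal minors. It turns out to be a power
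of $\hh$, to which the simple $p$-periodic orbits contribute their number. The
exponent cannot be negative, and this is our inequality.

\subsection{Main result: from few periodic orbits to the Steenrod power}
\label{sec:results}
All periodic orbits are contractible unless stated otherwise. Let
$\varphi=\varphi_H$ be non-degenerate, let $\PP$ be the set of its 1-periodic
orbits, and set
$$
\|H\|=\int_0^1\big(\max H_t-\min H_t\big)\,dt .
$$
A prime $p$ is \emph{admissible} if $\varphi^p$ is non-degenerate and no
non-contractible 1-periodic orbit has a contractible $p$-th iterate. Only
finitely many free homotopy classes contain 1-periodic orbits, so all large
primes are admissible when $\varphi$ is strongly non-degenerate. Denote by
$N_p$ the number of simple $p$-periodic orbits up to time shift. Each of them
accounts for $p$ periodic points.

Write $\mu$ for the Conley--Zehnder index and $\hmu$ for the mean index. For
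$x\in\PP$ with a capping $\bx$, the numbers
$$
\delta_p(x)=\mu\big(\bx^p\big)-p\mu(\bx),\qquad e(x)=\hmu(\bx)-\mu(\bx)
$$
do not depend on the capping, and $|e(x)|<n$.

Fix a ground field. The Floer differential of $\varphi$ is a square matrix over
the Novikov field, with rows and columns labeled by $\PP$. Its rank is
$r=\big(|\PP|-\dim\Ho^*(M)\big)/2$. Add one more column, a cocycle $c$
representing $\varpi$. The rank becomes $r+1$. Every non-zero minor of this
size involves the new column, and these minors are independent of the choice
of $c$.

\begin{Definition}
A \emph{marking} is a pair of subsets $W,Y\subset\PP$ with $|W|=r$ and
$|Y|=r+1$ such that the minor with columns $W\cup\{c\}$ and rows $Y$ has the
least valuation among the minors of size $r+1$. The \emph{$p$-twist} and the
\emph{mean twist} of $\varphi$ are
\begin{align*}
\tw_p(\varphi)&=(p-1)(n+r)+\sum_{y\in Y}\delta_p(y)-\sum_{w\in W}\delta_p(w),\\
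\tw(\varphi)&=n+r+\sum_{y\in Y}e(y)-\sum_{w\in W}e(w),
\end{align*}
where the marking is taken over $\F_p$ and over $\Q$, respectively. If there
are several markings, we take the largest value.
\end{Definition}

When the actions are generic, $W$ consists of the lower ends of the finite bars
of $\varphi$, and $Y$ of their upper ends and the action carrier of $\varpi$.
When the Floer differential vanishes, $W=\emptyset$ and $Y=\{x\}$, where $\bx$
is a term of least action in $c$. Then $\mu(\bx)=n$ and
\begin{equation}
\label{eq:minimal}
\tw_p(\varphi)=\mu\big(\bx^p\big)-n .
\end{equation}

\begin{Theorem}
\label{thm:main}
Let $\varphi=\varphi_H$ be a non-degenerate Hamiltonian diffeomorphism of a
closed symplectic manifold and let $p$ be an admissible prime. If
$$
N_p<\tw_p(\varphi),
$$
then $\QS_p(\varpi)$ is deformed. More precisely, it has a non-zero term coming
from a spherical class $A$ with
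$$
0<\omega(A)\le p\|H\|\qquad\text{and}\qquad 2c_1(A)\ge\tw_p(\varphi)-N_p .
$$
\end{Theorem}

For every prime $p$, the theorem fails if equality is allowed in the
hypothesis, and the factor $p$ in the area bound cannot be lowered; see
Section \ref{sec:sharp}.

The case where $M$ is monotone, $p=2$ and $r=N_2=0$ contains the first step in
the proof of the main theorem of \cite{CGG}. The second step there shows that,
were $\QS_2(\varpi)$ undeformed, some iterate of any pseudo-rotation would have
positive 2-twist.

\begin{Corollary}
\label{cor:minimal}
Let $\varphi$ be non-degenerate with $|\PP|=\dim\Ho^*(M;\Q)$, and set
$\rho=n+\min_{x\in\PP}e(x)>0$. Then
$$
N_p>\rho p-2n
$$
for every admissible prime $p$ such that $\QS_p(\varpi)$ is undeformed. In
particular, this holds for all admissible primes when $M$ is not uniruled.
\end{Corollary}

Thus, for strongly non-degenerate maps, the one orbit of period $p$ found in
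\cite{BSWX} is replaced by linearly many. If $M$ is not uniruled, summing over
primes gives at least $(\rho/2+o(1))k^2/\log k$ simple orbits of period at most
$k$. This is the quadratic rate asked for by Albach, Hryniewicz and Oancea in
\cite{AHO}. The next corollary makes no assumption on the number of fixed
points.

\begin{Corollary}
\label{cor:general}
Let $\varphi$ be strongly non-degenerate and assume that
$\liminf_{p\to\infty}N_p/p<\tw(\varphi)$. Then $\QS_p(\varpi)$ is deformed for
infinitely many primes $p$, and $M$ is uniruled. In particular, $M$ is uniruled
if it admits a strongly non-degenerate map with finitely many periodic points,
some iterate of which has positive mean twist.
\end{Corollary}

\begin{Remark}
One would like to know that \emph{every} Hamiltonian diffeomorphism with
finitely many periodic points forces $M$ to be uniruled. We do not prove this.
The mean twist is positive when $r=0$, and also when all fixed points are
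hyperbolic, but in general we have no control over its sign. By Corollary
\ref{cor:general}, a strongly non-degenerate counterexample would have to
satisfy $\tw(\varphi^k)\le0$ for all $k$. Unlike \cite{Sh2,BSWX}, we do not
treat degenerate fixed points.
\end{Remark}

\section{Conventions and notation}
\label{sec:conv}
Signs of the action and of the index are as in \cite{CGG}. Thus the Floer
differential raises both, and a non-degenerate maximum of a small autonomous
Hamiltonian has index $n$. We grade a capped orbit by $\mu+n$ and call the
orbit \emph{even} or \emph{odd} accordingly. We use the standard facts that
$\hmu(\bx^k)=k\hmu(\bx)$, that $|\hmu-\mu|<n$ for non-degenerate orbits, and
that a non-degenerate odd order iterate has the parity of the original orbit;
see \cite{SZ}.

For a ring $R$, let $\Lambda(R)$ consist of the series
$\sum a_iT^{\lambda_i}$ with $a_i\in R$ and real $\lambda_i\to\infty$. The
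\emph{valuation} $\nu$ of a series is its least exponent, and
$\Lambda_0(R)=\{\nu\ge0\}$. The valuation of a vector is the least valuation
of its coordinates. The \emph{reduction} of an object defined over
$\Lambda_0(R)$ is obtained by discarding all positive powers of $T$; for maps
it is denoted by a bar.

The Floer complex $\CF(\varphi)$ is the free $\Lambda_0(\F_p)$-module on $\PP$,
graded modulo two, in which a trajectory of energy $E$ has weight $T^E$. Hence
the differential $d_{Fl}$ has zero reduction. A capped orbit $\bx$ of action
$a$ is identified with $T^ax$, so that valuation is action. The complex and the
cocycle $c$ are defined over $\Z$.

We use the following normal form; see \cite{UZ,Sh3}. If $R$ is a field, a
finitely generated free differential module over $\Lambda_0(R)$ has a basis
$\xi_j,\,a_i,\,b_i$ with
\begin{equation}
\label{eq:normal}
d\xi_j=0,\qquad da_i=T^{\beta_i}b_i,\qquad\beta_i\ge0 .
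\end{equation}
In the presence of a grading modulo two, the basis can be taken homogeneous.
Fix such a basis for $\CF(\varphi)$. Then $i=1,\ldots,r$ and all $\beta_i>0$.
We choose the cocycle representing $\varpi$ in the form $c=\sum c_j\xi_j$. Then
$\nu(c)$ is the spectral invariant of $\varpi$, and therefore
\begin{equation}
\label{eq:spectral}
\nu(c)\le\int_0^1\max H_t\,dt .
\end{equation}

For a linear map $f\colon E\to E'$ of rank $k$, we set
$$
\Det f={\textstyle\bigwedge^k}f\in
{\textstyle\bigwedge^k}E^*\otimes{\textstyle\bigwedge^k}E' .
$$
For $z\in E'$, the coordinates of $\Det f\wedge z$ are, up to sign, the minors
of size $k+1$ of the matrix of $f$ bordered by the column $z$. They do not
change when an element of the image of $f$ is added to $z$. Finally, $\doteq$
stands for equality up to a factor in $\F_p^\times$.

\section{Preliminaries}
\label{sec:prelim}
We rely on three properties of $\Z_p$-equivariant Floer theory, (P1)--(P3)
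below. The theory was developed in \cite{Se,ShZ} for exact and aspherical
manifolds and in \cite{Wi,Sh3} for monotone ones; for $p=2$ see also
\cite[Sect.\ 3]{CGG}. For all primes and all closed manifolds it is
constructed in \cite{BX} and reviewed in \cite[Sect.\ 2]{BSWX}. Everything
else in the proof is linear algebra.

\subsection{Equivariant pair-of-pants product}
Let $\hh$ be a variable of degree one. Set $u=\hh$ if $p=2$ and $u=\hh^2$ if
$p$ is odd, and let $\K=\F_p((u))$. For odd $p$ there is also an exterior
variable $\theta$ of degree one. For $p=2$, all expressions containing $\theta$
are to be omitted and parities ignored.

Let $V$ be a complex with an action of $\Z_p$ generated by $\sigma$. Its
\emph{Tate complex} $\hC(\Z_p;V)$ is $V\oplus\theta V$ with scalars extended
from $\F_p$ to $\K$. The differential is the sum, with the usual signs, of
$d_V$ and the map
\begin{equation}
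\label{eq:group}
\begin{cases}
v\mapsto\theta(1-\sigma)v,\quad
\theta v\mapsto u(1+\sigma+\ldots+\sigma^{p-1})v&\text{for odd }p,\\
v\mapsto u(1+\sigma)v&\text{for }p=2.
\end{cases}
\end{equation}
It is acyclic if $V$ is acyclic, or if $V$ is a free $\Z_p$-module with zero
differential. On cocycles of a given parity, the map $v\mapsto v^{\otimes p}$
is additive up to a coboundary in $\hC(\Z_p;V^{\otimes p})$; see
\cite{Se,ShZ}.

Let $p$ be admissible for $\varphi$.

\begin{itemize}
\item[(P1)] The equivariant Floer complex $(C,d)$ of $\varphi^p$ is the free
module over $\Lambda_0(\F_p[[u]])$ on the elements $y$ and $\theta y$, where
$y$ runs through the $p$-periodic orbits. Its differential is odd. The
reduction $\bar d$ is given by \eqref{eq:group}, where $\sigma$ is the time
shift.
\end{itemize}

Call the generators $x^p$ and $\theta x^p$ with $x\in\PP$ \emph{iterated} and
the remaining ones \emph{simple}. Then $\bar d$ vanishes on the iterated
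generators and preserves the span of the simple ones. Set
$\hC=C\otimes\Lambda_0(\K)$. In the reduction of $\hC$ the span of the simple
generators is acyclic, so the iterated generators form a basis of the
cohomology.

\begin{itemize}
\item[(P2)] The equivariant pair-of-pants product is an even chain map
$$
\wp\colon\hC\big(\Z_p;\CF(\varphi)^{\otimes p}\big)\to\hC
$$
over $\Lambda_0(\K)$. On the cohomology of the reductions,
$$
\bar\wp\big(x^{\otimes p}\big)\doteq\hh^{m(x)}x^p,\qquad
\bar\wp\big(\theta x^{\otimes p}\big)\doteq\hh^{m(x)}\theta x^p,\qquad
m(x)=(p-1)n-\delta_p(x).
$$
\end{itemize}

The content of (P2) is that the local product at $x$ is an isomorphism on Tate
cohomology. The exponent is then dictated by the grading. For $p=2$ this is
\cite[Prop.\ 6.7]{Se}.

\subsection{Quantum Steenrod power}
The class $\QS_p(\varpi)$ is a sum of terms
$T^{\omega(A)}\hh^j\theta^\epsilon\alpha$, where $A$ is a spherical class,
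$\alpha\in\Ho^*(M;\F_p)$, $\epsilon\in\{0,1\}$, $\hh^j$ is a non-negative power
of $u$, and
\begin{equation}
\label{eq:degree}
2c_1(A)+j+\epsilon+|\alpha|=2np .
\end{equation}
The term with $A=0$ is the classical power, a non-zero multiple of
$\hh^{2(p-1)n}\varpi$. All other terms have $\omega(A)>0$.

\begin{itemize}
\item[(P3)] The equivariant PSS map $\Phi_{eq}$, from classes of this form to
the cohomology of $C\otimes\Lambda(\F_p[[u]])$, is even and linear over
$\Lambda(\F_p[[u]])$. In the cohomology of $\hC\otimes\Lambda(\K)$,
$$
\Phi_{eq}\big(\QS_p(\varpi)\big)\doteq\big[\wp\big(c^{\otimes p}\big)\big].
$$
If $\nu(\eta)>\lambda$, then $\Phi_{eq}(\eta)$ is represented by a cocycle of
valuation greater than $\lambda+p\int_0^1\min H_t\,dt$.
\end{itemize}

The last assertion is the usual energy estimate for PSS maps.

\subsection{Enter the finite bars}
For $a\in\CF(\varphi)$, let $a^{(p)}$ be the result of substituting $T^p$ for
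$T$ in the coordinates of $a$. On scalars this is the $p$-th power map. Let $B$
be the free $\Lambda_0(\K)$-module on the elements $x$ and $\theta x$ with
$x\in\PP$. The elements $\xi_j^{(p)}$, $a_i^{(p)}$, $b_i^{(p)}$ and their
products with $\theta$ form another basis of $B$. The next lemma is a version
of a computation in \cite{Sh3}. We include a proof because we need to know the
powers of $\hh$.

\begin{Lemma}
\label{lem:model}
There are a differential $d_B$ on $B$ and an even chain map $\CS\colon B\to\hC$
with the following properties.
\begin{itemize}
\item[(a)] We have
$$
d_Ba_i^{(p)}\doteq\hh^{1-p}T^{p\beta_i}b_i^{(p)},\qquad
d_B\theta a_i^{(p)}\doteq\hh^{1-p}T^{p\beta_i}\theta b_i^{(p)},
$$
and $d_B$ vanishes on the other elements of this basis.
\item[(b)] On the cohomology of the reductions,
$\bar\CS(x)\doteq\hh^{m(x)}x^p$ and
$\bar\CS(\theta x)\doteq\hh^{m(x)}\theta x^p$ for all $x\in\PP$.
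\item[(c)] The cocycles $\CS\big(c^{(p)}\big)$ and $\wp\big(c^{\otimes p}\big)$
are cohomologous over $\Lambda(\K)$.
\item[(d)] The map $\CS$ is injective and $\hC=\CS(B)\oplus Q$, where $Q$ is a
subcomplex with a basis of the form $q_k,\,dq_k$.
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{eq:normal}, $\CF(\varphi)$ is a direct sum of complexes $V$ of the
form $\langle\xi_j\rangle$ or $\langle a_i,b_i\rangle$. Each $V^{\otimes p}$ is
an invariant subcomplex of $\CF(\varphi)^{\otimes p}$. We first define a chain
map $\iota$ from $B$ to the Tate complex of $\CF(\varphi)^{\otimes p}$, one
summand at a time. For $V=\langle\xi\rangle$ the Tate differential is zero, and
we send $\xi^{(p)}$ and $\theta\xi^{(p)}$ to $\xi^{\otimes p}$ and
$\theta\xi^{\otimes p}$.

Let $V=\langle a,b\rangle$ with $da=T^\beta b$, and grade it by integers so
that $|b|=|a|+1$. Consider first the same complex over $\F_p$, with $T^\beta$
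replaced by $1$. Filter $V^{\otimes p}$ by the number $k$ of factors equal to
$b$. The pieces with $0<k<p$ are free $\Z_p$-modules, so their Tate complexes
are acyclic. Cancelling them leaves a complex on the generators
$a^{\otimes p},\theta a^{\otimes p},b^{\otimes p},\theta b^{\otimes p}$. It
maps quasi-isomorphically to $\hC(\Z_p;V^{\otimes p})$, each generator going to
itself plus terms with larger $k$. Since $V$ is acyclic, so is this complex.
Its differential has degree one, and $|b^{\otimes p}|=|a^{\otimes p}|+p$. Hence
it takes $a^{\otimes p}$ and $\theta a^{\otimes p}$ to non-zero multiples of
$\hh^{1-p}b^{\otimes p}$ and $\hh^{1-p}\theta b^{\otimes p}$. Now replace $b$ by
$T^\beta b$. This yields (a) and a chain map $\iota$ whose reduction sends each
basis element to the corresponding tensor power.

Set $\CS=\wp\circ\iota$. The map $v\mapsto v^{\otimes p}$ is additive in Tate
cohomology and raises scalars to the $p$-th power. Therefore $\bar\iota$ sends
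$x$ and $\theta x$ to the classes of $x^{\otimes p}$ and $\theta x^{\otimes p}$,
and (b) follows from (P2). For the same reason
$\iota(c^{(p)})=\sum c_j^p\xi_j^{\otimes p}$ is cohomologous to
$c^{\otimes p}$, which gives (c).

Since $\bar d_B=0$, part (b) shows that $\bar\CS$ is an injective
quasi-isomorphism. The ring $\Lambda_0(\K)$ is local. So $\CS$ is injective,
and its cokernel is a free module with acyclic reduction. In the normal form
\eqref{eq:normal} of the cokernel there are thus no $\xi_j$ and all $\beta_i$
vanish. Lifting the generators $a_i$ of this normal form to homogeneous
elements $q_k\in\hC$, we obtain (d).
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

\subsection{The determinant argument}
From now on, when $p$ is odd, $d$ and $d_B$ denote the components of the
differentials going from odd to even elements. When $p=2$ they denote the
entire differentials. In both cases each $x\in\PP$ labels exactly one column and
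one row of $d_B$, since for odd $p$ one of $x,\theta x$ is even and the other
is odd. In the same way $x$ labels one iterated column and one iterated row of
$d$. Fix a marking $(W,Y)$ over $\F_p$ realizing $\tw_p(\varphi)$.

\emph{Step 1: the simple orbits.} We claim that $\bar d$ has a minor of maximal
rank, with a set $U$ of simple columns and a set $V$ of simple rows, equal to
\begin{equation}
\label{eq:simple}
\pm\hh^{N_p}.
\end{equation}
Indeed, by (P1), $\bar d$ is zero outside of diagonal blocks, one for each of
the $N_p$ simple orbits. For $p=2$, every block has rank one and a minor equal
to $\hh$, which proves the claim.

Let $p$ be odd. The block of an odd orbit is $1-\sigma$. It has rank $p-1$ and
a minor of this size equal to $\pm1$. The block of an even orbit is
$u(1+\ldots+\sigma^{p-1})$. It has rank one and a minor equal to $\pm\hh^2$. It
remains to see that exactly half of the simple orbits are even. The Floer
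complexes of $\varphi$ and $\varphi^p$ have the same Euler characteristic, and
$x^p$ has the parity of $x$. Hence the simple orbits contribute zero to the
Euler characteristic, as required.

\emph{Step 2: the bordered minor.} Set
$\nu_0=p\big(\beta_1+\ldots+\beta_r+\nu(c)\big)$. With rows and columns labeled
by $\PP$, Lemma \ref{lem:model}(a) gives
$$
\Det d_B\wedge c^{(p)}\doteq\hh^{(1-p)r}\big(\Det d_{Fl}\wedge c\big)^{(p)} .
$$
By \eqref{eq:normal} and the choice of $c$, this tensor has valuation $\nu_0$.
Let $D$ be the coefficient of $T^{\nu_0}$ in it. By the definition of a marking,
the $(W,Y)$-coordinate of $D$ is a non-zero multiple of $\hh^{(1-p)r}$.

Let $\pi\colon\hC\to B$ be the projection along $Q$ from Lemma
\ref{lem:model}(d). Then $d=\CS d_B\pi+d_Q$, where $d_Q$ is the differential of
$Q$ extended by zero. The map $d_Q$ has the same rank as its reduction, and
this reduction is $\bar d$. Consequently,
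\begin{equation}
\label{eq:val}
\nu(\Det d)=p(\beta_1+\ldots+\beta_r),
\end{equation}
and the coefficient of $T^{\nu_0}$ in $\Det d\wedge\CS\big(c^{(p)}\big)$ is
$$
\pm\big(\bar\pi^*\otimes\bar\CS\big)(D)\wedge\Det\bar d .
$$

Consider the coordinate of this tensor with columns $W\cup U$ and rows
$Y\cup V$, where $W$ and $Y$ now label iterated generators. The second factor
involves only simple rows and columns. So this coordinate is, up to sign, the
product of \eqref{eq:simple} and the $(W,Y)$-coordinate of the first factor.
The latter depends only on the restriction of $\bar\pi$ to the iterated
generators and on the iterated components of $\bar\CS$. These are the mutually
inverse maps induced on the cohomology of the reductions. By Lemma
\ref{lem:model}(b) they are diagonal, with entries $\hh^{-m(x)}$ and
$\hh^{m(x)}$ up to constants. Hence the coordinate in question is a non-zero
multiple of $\hh^s$, where
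\begin{equation}
\label{eq:s}
\begin{aligned}
s&=N_p-(p-1)r+\sum_{y\in Y}m(y)-\sum_{w\in W}m(w)\\
 &=N_p+2(p-1)n-\tw_p(\varphi).
\end{aligned}
\end{equation}
The second equality uses $m=(p-1)n-\delta_p$ and $|Y|=|W|+1$.

\emph{Step 3: divisibility.} Let $\hh^j$ be the least power of $\hh$ among the
terms of $\QS_p(\varpi)$ of area at most $p\|H\|$. There are such terms, for
instance the classical one. Then
$$
\QS_p(\varpi)=\hh^j\eta_0+\eta_1,\qquad\nu(\eta_1)>p\|H\|,
$$
where $\eta_0$ contains no negative powers of $\hh$. By (P3), the classes
$\Phi_{eq}(\eta_0)$ and $\Phi_{eq}(\eta_1)$ are represented by even cocycles
$z_0$ and $z_1$ in $C\otimes\Lambda(\F_p[[u]])$. By (P3) and
\eqref{eq:spectral}, we may assume that
$$
\nu(z_1)>p\int_0^1\max H_t\,dt\ge p\,\nu(c).
$$
In view of \eqref{eq:val}, the tensor $\Det d\wedge z_1$ then has valuation
greater than $\nu_0$. On the other hand, (P3) and Lemma \ref{lem:model}(c) imply
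that
$$
\Det d\wedge\CS\big(c^{(p)}\big)\doteq
\hh^j\Det d\wedge z_0+\Det d\wedge z_1 .
$$
By Step 2, one coordinate of $\Det d\wedge z_0$ therefore has a non-zero
multiple of $\hh^{s-j}$ as its coefficient of $T^{\nu_0}$. This coordinate is a
minor of a matrix with entries in $\Lambda(\F_p[[u]])$, and so it contains no
negative powers of $\hh$. We conclude that $j\le s$, i.e.,
\begin{equation}
\label{eq:key}
j\le2(p-1)n-\big(\tw_p(\varphi)-N_p\big).
\end{equation}

Assume now that $N_p<\tw_p(\varphi)$. Take a non-zero term
$T^{\omega(A)}\hh^j\theta^\epsilon\alpha$ of $\QS_p(\varpi)$ with
$\omega(A)\le p\|H\|$. By \eqref{eq:key}, $j<2(p-1)n$. So this term is not the
classical one, and $\omega(A)>0$. We also have $\epsilon+|\alpha|\le2n$: for
odd $p$ the left-hand side is even by \eqref{eq:degree}, and for $p=2$ we have
$\epsilon=0$. Now \eqref{eq:degree} and \eqref{eq:key} give
$2c_1(A)\ge\tw_p(\varphi)-N_p$. This proves Theorem \ref{thm:main}.
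\hfill$\qed$

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{cor:minimal}]
For every $p$ we have
$$
\dim\Ho^*(M;\Q)\le\dim\Ho^*(M;\F_p)\le|\PP|,
$$
so the Floer differential of $\varphi$ vanishes over $\F_p$. Suppose that
$\QS_p(\varpi)$ is undeformed. Theorem \ref{thm:main} and \eqref{eq:minimal}
give
$$
N_p\ge\mu\big(\bx^p\big)-n>p\hmu(\bx)-2n
$$
for a capped orbit with $\mu(\bx)=n$. Finally, $\hmu(\bx)=n+e(x)\ge\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
Take a marking over $\Q$ realizing $\tw(\varphi)$. The corresponding minor is a
series with integer coefficients. If $p$ does not divide its leading
coefficient, this minor keeps its valuation modulo $p$. The valuations of the
other minors can only increase, and the rank of $d_{Fl}$ is still $r$. Thus we
have a marking over $\F_p$ for all large $p$. Since $|\delta_p(x)-pe(x)|<n$,
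$$
\tw_p(\varphi)\ge p\tw(\varphi)-(n+r)-(2r+1)n
$$
for such $p$. Hence $N_p<\tw_p(\varphi)$ for infinitely many admissible primes,
and Theorem \ref{thm:main} applies. If a map has finitely many periodic points,
then each of its iterates has $N_p=0$ for all large $p$. This gives the last
assertion.
\end{proof}

\subsection{Sharpness}
\label{sec:sharp}
Fix a prime $p$.

\begin{Example}[The number of orbits]
On the two-torus, $\QS_p(\varpi)$ is undeformed. Let
$H=f(\cos2\pi x_1+2\cos2\pi x_2)$ with $f'>0$. This function has four critical
points. Its contractible regular level curves fill two punctured disks,
centered at the maximum and at the minimum. Given an irrational
$\tau\in(0,1)$, choose $f$ so that the rotation number of $\varphi_H$ has the
following properties. On the second disk it is less than $1/p$ in absolute
value. On the first disk it equals $\tau$ at the center, takes each value
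$k/p\in(0,\tau)$ exactly once and with non-zero derivative, and takes no other
value in $\frac1p\Z$.

Near the circle with rotation number $k/p$, use action-angle coordinates
$(I,\vartheta)$ with $\vartheta\in\mathbb R/\Z$. There $\varphi_H$ is the
rotation by $k/p$ composed with the time-one map of a function $g(I)$ having a
non-degenerate critical point $I_0$. Replace $g$ by
$g+\varepsilon\chi(I)\cos2\pi p\vartheta$, where $\chi$ is a cut-off function
equal to one near $I_0$. The new flow still commutes with the rotation. For
small $\varepsilon$, the angular displacement of its time-$p$ map vanishes on
one graph over the circle. On this graph the radial displacement is
$\pm2\pi p^2\varepsilon\sin2\pi p\vartheta+O(\varepsilon^2)$ in the $C^1$-sense.
So the circle breaks into exactly two non-degenerate $p$-periodic orbits.

Doing this for every $k$, we obtain a map $\varphi$ with $|\PP|=4$ and
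$N_p=2\lfloor p\tau\rfloor$. The maximum $\bx$ is the only 1-periodic orbit of
index one, and $\mu(\bx^p)=2\lfloor p\tau\rfloor+1$. By \eqref{eq:minimal},
$N_p=\tw_p(\varphi)$.
\end{Example}

\begin{Example}[The area]
Let $\varphi_H$ be the rotation of a sphere of area $a$ by the angle
$2\pi\tau$, where $\tau\in(1/p,2/p)$ is irrational. Then $N_p=0$,
$\tw_p(\varphi_H)=2$ and $\|H\|=\tau a$. Theorem \ref{thm:main} produces a class
with $0<\omega(A)\le p\tau a$. Necessarily $\omega(A)\ge a$, and $p\tau a\to a$
as $\tau\to1/p$.
\end{Example}

\end{document}
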